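\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[left=3cm,right=3cm,top=3cm,bottom=3.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\Int}{\operatorname{int}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Modica's estimate and the classification of minimizers for the planar multi-well Allen--Cahn system}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

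\begin{abstract}
We study the entire solutions $u:\R^2\to\R^2$ of $\Delta u=W_u(u)$ for the standard multi-well potential $W(u)=\frac12\prod_j|u-a_j|^2$, with arbitrary distinct wells. We prove that all of them satisfy
\[
|\nabla u|^2+2|\det\nabla u|\le 2W(u),
\]
which contains Modica's inequality. Among solutions with linear energy growth, stability, minimality and equality in this bound turn out to be equivalent. We then determine all entire minimizers. Besides the wells and the heteroclinic connections there is, up to rigid motions, exactly one $(k-3)$-parameter family of junctions for each convex cycle of $k$ connections. In particular, for three wells the triple junction is unique and nondegenerate.
\end{abstract}

\tableofcontents

\section{Introduction}

The bounded solutions of the scalar equation
\[
\Delta u=W'(u),\qquad W(u)=\tfrac14(1-u^2)^2,\qquad u:\R^2\to\R,
\]
obey two rigidity principles. All of them satisfy Modica's inequality \cite{Mo}
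\begin{equation}\label{modica}
\tfrac12|\nabla u|^2\le W(u).
\end{equation}
Moreover the stable ones, and in particular the minimizers, can be listed: they are the constants $\pm1$ and the heteroclinic profile, up to rigid motions \cite{GG,AC}.

It is natural to ask what remains of this for the system
\begin{equation}\label{system}
\Delta u=W_u(u),\qquad u:\R^2\to\R^2,
\end{equation}
with energy
\[
\J_\Omega(u)=\int_\Omega\Big(\frac12|\nabla u|^2+W(u)\Big)dxdy .
\]
For a general potential both principles fail. If two wells are joined by two nondegenerate minimal connections, there are layered solutions that pass from one connection to the other \cite{ABG,Sch}. In a symmetric setting, Fusco, Gronchi and Novaga \cite{FGN} obtained such solutions as limits of solutions that are $L$-periodic in $x$ and tend to the wells as $y\to\pm\infty$. For the latter the Hamiltonian identity in $y$ reads
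\[
\int_0^L\Big(\frac12|\nabla u|^2-W(u)\Big)dx=\int_0^L|u_x|^2dx,
\]
so they violate \eqref{modica}. See \cite{Sm,BLO} for other examples. The loss of \eqref{modica}, and of the monotonicity formula that it implies, is a central difficulty of the vector theory \cite{A,B}.

With three wells a new object appears, the triple junction. It was constructed among equivariant maps by Bronsard, Gui and Schatzman \cite{BGS}, and as a minimizer without symmetry by Alikakos and Geng \cite{AG} and by Sandier and Sternberg \cite{SS}. Geng \cite{G} has shown, for a class of potentials, that a minimizer is constant, one-dimensional, or of triple junction type. Four-junctions are studied in \cite{AFG}. To the best of our knowledge it has remained open, even for $W(u)=\frac12|u^3-1|^2$, whether the triple junction is unique, whether it is nondegenerate, and whether \eqref{modica} holds.

We settle these questions, and list all minimizers, for the standard potentials
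\begin{equation}\label{model}
W(u)=\tfrac12|P(u)|^2,\qquad P(u)=\prod_{j=1}^N(u-a_j),\qquad u\in\C=\R^2,
\end{equation}
where $N\ge2$ and the wells $a_1,\dots,a_N$ are distinct and otherwise arbitrary. The starting point is that the maximum principle, which does not apply to \eqref{modica}, does apply to a stronger inequality. The property of $W$ that matters is that the Jacobi metric $2W|du|^2$ has nonpositive curvature. The same inequality then produces negative directions of the second variation, unless it is an identity. When it is an identity, the system reduces to a single scalar equation with a comparison principle. Our arguments use that both the domain and the target have dimension two.

Several ingredients come from earlier work. The connections of \eqref{model} were determined by Alikakos, Betel\'u and Chen \cite{ABC}. The first order equation \eqref{first} below, the identity \eqref{calib}, and the relation between junctions and convex polygons of critical values are known in supersymmetric field theory \cite{GiTo,CHT}. There the spaces of solutions are described on the basis of index counts and physical arguments \cite{GMW}; see also \cite{KKS}. Proving a gradient bound by translation and the strong maximum principle goes back to \cite{Mo,CGS}. The potential $h$ of the stress-energy tensor was used in \cite{Sm}, and by Wang \cite{Wa} to describe the ends of scalar solutions.

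The results are stated in Sections \ref{s11} and \ref{s12}. Theorems \ref{thm1}, \ref{thm2} and \ref{thm3} are proved in Sections \ref{s2}, \ref{s3} and \ref{s4}. The Appendix contains an elementary fact on linear elliptic equations in a polygon.

\subsection{The gradient bound}\label{s11}

Here $W:\R^2\to[0,+\infty)$ is any smooth function that satisfies
\begin{description}
\item[$\mathbf h$] $W$ is not constant on any open set, and $W\tr W_{uu}\ge|W_u|^2$.
\end{description}
The inequality says that $\log W$ is subharmonic on $\{W>0\}$. For \eqref{model} it holds with equality.

\begin{theorem}\label{thm1}
Assume $\mathbf h$ and let $u$ be a bounded solution of \eqref{system}. Then
\begin{equation}\label{bound}
|\nabla u|^2+2|\det\nabla u|\le2W(u)\qquad\text{in }\R^2 .
\end{equation}
Moreover:
\begin{enumerate}
\item[(i)] $R\mapsto\J_{B_R}(u)/R$ is nondecreasing, and $W(u)>0$ everywhere unless $u$ is constant.
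\item[(ii)] If $u(x,y)\to a_\pm$ as $y\to\pm\infty$, uniformly in $x$, where $a_\pm$ are zeros of $W$ with $W_{uu}(a_\pm)$ positive definite, then $u$ depends only on $y$.
\end{enumerate}
\end{theorem}

By (ii), for maps into $\R^2$, the layered and periodic solutions mentioned above cannot occur under assumption $\mathbf h$.

\subsection{Stable and minimizing solutions}\label{s12}

In this subsection $W$ is given by \eqref{model}, so that $W_u=P\overline{P'}$. We fix a primitive $f$ of $P$ and write
\[
z=x+iy,\qquad D=\partial_x-i\partial_y,\qquad \bar D=\partial_x+i\partial_y .
\]
Vectors are identified with complex numbers, and a dot denotes the Euclidean product.

A solution $u$ is a \emph{minimizer} if $\J_{B_R}(u)\le\J_{B_R}(u+v)$ for all $R$ and all $v\in C_c^\infty(B_R;\R^2)$. Its \emph{Morse index} is the supremum of the dimensions of the subspaces of $C_c^\infty(\R^2;\R^2)$ on which
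\[
Q(v)=\int_{\R^2}\big(|\nabla v|^2+W_{uu}(u)v\cdot v\big)dxdy
\]
is negative definite. It is \emph{stable} if the index is zero. A \emph{connection} is a nonconstant solution of $U''=W_u(U)$ that tends to wells at $\pm\infty$.

\begin{theorem}\label{thm2}
Let $u$ be a nonconstant solution of \eqref{system} with
\begin{equation}\label{linear}
\J_{B_R}(u)=O(R)\qquad\text{as }R\to+\infty,
\end{equation}
a condition satisfied by every minimizer. Then either $u(z)=U(z\cdot e)$ for a connection $U$ and a unit vector $e$, or $u$ has $k\ge3$ ends in the following sense.

There are distinct unit vectors $n_1,\dots,n_k$ in counterclockwise order, wells $b_1,\dots,b_k$, and connections $U_j$ from $b_j$ to $b_{j+1}$ (indices mod $k$) such that, locally uniformly in $z$,
\[
\lim_{t\to+\infty}u(z+tn_j)=U_j(z\cdot in_j).
\]
If $\Gamma$ is the union of the half-lines $\R_+n_j$, and $S_j$ is the sector between $n_{j-1}$ and $n_j$, then for some $C,\alpha>0$
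\begin{equation}\label{decay}
|u(z)-b_j|\le Ce^{-\alpha\dist(z,\Gamma)},\qquad z\in S_j .
\end{equation}

In both cases the following are equivalent:
\begin{enumerate}
\item[(i)] $u$ is a minimizer;
\item[(ii)] $u$ is stable;
\item[(iii)] equality holds in \eqref{bound} at some point;
\item[(iv)] after an orthogonal change of the variable $z$,
\begin{equation}\label{first}
\bar Du=\overline{P(u)} .
\end{equation}
\end{enumerate}
They hold for connections and whenever $k=3$. If they fail, the Morse index of $u$ is at least $k-3$.
\end{theorem}

We call $(b_1,\dots,b_k)$, $k\ge3$, a \emph{convex cycle} if each well $b_j$ is joined to $b_{j+1}$ by a connection and the points
\[
p_j=\overline{f(b_j)},\qquad j=1,\dots,k,
\]
are the vertices, in counterclockwise order, of a convex polygon $\Pi$. By vertices we always mean extreme points. We shall see that the $k$ connections bound a Jordan domain $\Omega$. Let $\Gamma$ be the union of the half-lines from the origin directed by the outer normals to the sides of $\Pi$.

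\begin{theorem}\label{thm3}
For each convex cycle and each $c\in\R^k$ there is exactly one solution $u_c:\R^2\to\Omega$ of \eqref{first} such that $\overline{f(u_c)}=\nabla h$ with
\begin{equation}\label{asym}
h(z)-\max_j\,(p_j\cdot z+c_j)\to0\qquad\text{as }\dist(z,\Gamma)\to+\infty .
\end{equation}
It has the following properties.
\begin{enumerate}
\item[(i)] $u_c$ is a minimizer with $k$ ends and a diffeomorphism of $\R^2$ onto $\Omega$.
\item[(ii)] $u_c=u_{c'}$ if and only if $c_j-c_j'$ is independent of $j$. Moreover $u_c(\cdot+\xi)=u_{c'}$ with $c'_j=c_j+p_j\cdot\xi$.
\item[(iii)] The bounded solutions of $\Delta v=W_{uu}(u_c)v$ form a space of dimension $k-1$.
\end{enumerate}
Conversely, every minimizer is a well, or $U(z\cdot e)$ for a connection $U$, or one of the maps $u_c$ composed with an orthogonal change of $z$.
\end{theorem}

\begin{corollary}\label{cor}
\emph{(i)} Let $N=3$. If some pair of wells is not joined by a connection, every minimizer is constant or one-dimensional. Otherwise, up to isometries of the $z$-plane, there is exactly one solution with three ends that satisfies \eqref{linear}. It is the only minimizer that is not constant or one-dimensional. The bounded solutions of its linearized equation are spanned by $u_x$ and $u_y$.

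\emph{(ii)} Let $P(u)=u^N-1$, $N\ge3$. Then any $k\ge3$ wells, suitably ordered, form a convex cycle. There is a minimizer with $N$ ends that commutes with the dihedral group of order $2N$. In particular, for $N=3$ every minimizing triple junction is equivariant after an isometry of the $z$-plane.
\end{corollary}

\section{The proof of Theorem \ref{thm1}}\label{s2}

By elliptic estimates all derivatives of $u$ are bounded. Set
\[
A=\bar Du,\quad B=Du,\quad V=W_u(u),\quad Z_+=|A|^2-2W(u),\quad Z_-=|B|^2-2W(u).
\]
We have $|A|^2=|\nabla u|^2-2\det\nabla u$ and $|B|^2=|\nabla u|^2+2\det\nabla u$. Thus \eqref{bound} means $Z_\pm\le0$. We shall also use the stress-energy tensor
\[
T=\big(\tfrac12|\nabla u|^2+W(u)\big)I-\nabla u^\top\nabla u,
\]
which satisfies $\operatorname{div}T=0$ and $\tr T=2W(u)$.

\medskip\noindent
Step 1. An equation for $Z_+$. The system reads $DA=\bar DB=V$. From $\bar D(2W(u))=\bar VA+V\bar B$ and $\bar D|A|^2=\bar A\,\bar DA+A\bar V$ we get
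\begin{equation}\label{dZ}
\bar DZ_+=\bar A\,\bar DA-V\bar B .
\end{equation}
Put $\tau=\frac12\tr W_{uu}(u)$, which is nonnegative. There is a complex function $\nu$ with $dV=\tau\,du+\nu\,d\bar u$. Hence $\bar DV=\tau A+\nu\bar B$ and $DV=\tau B+\nu\bar A$. When we apply $D$ to \eqref{dZ} the terms with $\nu$ cancel:
\[
\Delta Z_+=|\bar DA|^2+\bar A\,\bar DV-\bar B\,DV-|V|^2=|\bar DA|^2-|V|^2+\tau(|A|^2-|B|^2).
\]
Where $A\ne0$, \eqref{dZ} gives $|\bar DA|^2=|\bar DZ_++V\bar B|^2/|A|^2$. Therefore
\begin{equation}\label{eqZ}
\Delta Z_+=\beta\cdot\nabla Z_++\rho\,(Z_+-Z_-),\qquad \rho=\tau-\frac{|V|^2}{|A|^2},
\end{equation}
with a vector field $\beta$ that is smooth on $\{A\ne0\}$. By $\mathbf h$ we have $|V|^2\le2\tau W(u)$, and so
\begin{equation}\label{rho}
\rho\ge\frac{\tau Z_+}{|A|^2}.
\end{equation}

\medskip\noindent
Step 2. Suppose that $m=\sup\max(Z_+,Z_-)>0$. Replacing $u$ by a limit of its translates, we can assume that the supremum is attained. Replacing $u(z)$ by $u(\bar z)$ if necessary, we can assume that it is attained by $Z_+$. Near any point where $Z_+=m$ we have $A\neq0$, $\rho\ge0$ and
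\[
(\Delta-\beta\cdot\nabla-\rho)(Z_+-m)=\rho\,(m-Z_-)\ge0 .
\]
The strong maximum principle gives $Z_+\equiv m$, and then $\rho\,(m-Z_-)\equiv0$.

On the open set $\{Z_-<m\}$ we thus have $\tau=0$ by \eqref{rho}, and so $V=0$. We also have $\det\nabla u\ne0$ there. If this set were not empty, $W$ would be constant on an open set. Hence $Z_-\equiv m$, that is,
\[
\det\nabla u=0,\qquad |\nabla u|^2=2W(u)+m .
\]

\medskip\noindent
Step 3. The contradiction. The matrix $\nabla u$ now has rank one everywhere. Let $t$ be a smooth unit vector field that spans its kernel. Then $T=|\nabla u|^2\,t\otimes t-\frac m2I$, and the component of $\operatorname{div}T=0$ orthogonal to $t$ gives $(t\cdot\nabla)t=0$. So the integral curves of $t$ are complete straight lines. Being disjoint, they are parallel. It follows that $u(z)=U(z\cdot e)$, where
\[
U''=W_u(U),\qquad |U'|^2=2W(U)+m .
\]
By the Maupertuis principle, $U$ parametrizes a geodesic of infinite length of the metric $(2W+m)|du|^2$. This metric is complete. It has nonpositive curvature because, by $\mathbf h$, $\log(2W+m)$ is subharmonic. By the Cartan--Hadamard theorem the geodesic is unbounded. This contradiction proves \eqref{bound}.

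\medskip\noindent
Step 4. Proof of (i). Set
\[
\omega=W(u)-\tfrac12|\nabla u|^2\ge|\det\nabla u| .
\]
Integrating $\operatorname{div}(Tz)=2W(u)$ over $B_R$ gives
\[
R\frac{d}{dR}\J_{B_R}(u)-\J_{B_R}(u)=R\int_{\partial B_R}|\partial_ru|^2+\int_{B_R}\omega\ge0 .
\]
Next, $\mathbf h$ and \eqref{bound} give $|\nabla (W(u))|\le CW(u)$. If $W(u)$ vanishes at one point it therefore vanishes identically, and then $\nabla u=0$.

\medskip\noindent
Step 5. A convex potential. Since $\operatorname{div}T=0$, there is a smooth function $h$, unique up to an affine function, such that
\begin{equation}\label{airy}
\nabla^2h=\Lambda:=(\tr T)I-T=\omega I+\nabla u^\top\nabla u,\qquad\Delta h=2W(u).
\end{equation}
Because $\omega\ge0$, the function $h$ is convex. Hence the closure $\Pi$ of $\nabla h(\R^2)$ is convex, and $\Int\Pi\subset\nabla h(\R^2)$; see \cite[Sections 23--24]{Ro}.

For a unit vector $e$, let $\Pi_e$ be the face of $\Pi$ on which $p\cdot e$ is maximal. From $(\nabla h(z)-\nabla h(z'))\cdot(z-z')\ge0$ we obtain
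\begin{equation}\label{face}
|z_l|\to+\infty,\quad \frac{z_l}{|z_l|}\to e,\quad\nabla h(z_l)\to p\qquad\Longrightarrow\qquad p\in\Pi_e .
\end{equation}

\medskip\noindent
Step 6. Proof of (ii). If $a$ is a nondegenerate zero of $W$, there are $r_0,\alpha_0>0$ such that $\Delta|u-a|^2\ge\alpha_0|u-a|^2$ where $|u-a|\le r_0$. By comparison,
\begin{equation}\label{exp}
|u-a|\le r_0\ \text{ in }B_R(z)\qquad\Longrightarrow\qquad|u(z)-a|\le Ce^{-\alpha R}.
\end{equation}
Here and below $C$ and $\alpha$ are positive constants that may change from line to line.

In the situation of (ii) we get $|\Lambda|\le2W(u)\le Ce^{-\alpha|y|}$. So $\nabla h$ tends to constants $p_\pm$ as $y\to\pm\infty$, uniformly in $x$. By \eqref{face}, $\Pi_e$ contains $p_+$ or $p_-$ for every non-horizontal $e$. Hence $\Pi$ is the segment $[p_-,p_+]$, and $\Lambda e\equiv0$ for some unit vector $e$. Since $|\partial_eu|^2\le\Lambda e\cdot e$, we have $\partial_eu=0$. If $e$ is not horizontal, then $u$ is constant. The proof of Theorem \ref{thm1} is complete.

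\section{The proof of Theorem \ref{thm2}}\label{s3}

From now on $W$ is given by \eqref{model}. Every solution satisfies
\[
\Delta|u|^2\ge2\Re\big(\bar uP(u)\overline{P'(u)}\big)\ge|u|^{2N}-C .
\]
By the Keller--Osserman estimate every entire solution is bounded, so Theorem \ref{thm1} applies. A minimizer satisfies \eqref{linear}, as one sees by comparing it with a map that equals a well in $B_{R-1}$ and equals $u$ near $\partial B_R$.

We keep the notation of Section \ref{s2}, assume that $u$ is nonconstant, and set $q=|P(u)|>0$.

\subsection{Basic lemmas}

\begin{lemma}\label{rigid}
If equality holds in \eqref{bound} at one point, then $u$ solves \eqref{first} after an orthogonal change of $z$. Every entire solution of \eqref{first} is a minimizer.
\end{lemma}

\begin{proof}
After a reflection, $Z_+$ vanishes at some point. At any such point $|A|=q>0$. For \eqref{model} equality holds in \eqref{rho}, so near this point \eqref{eqZ} is a linear homogeneous equation for $Z_+\le0$ with bounded coefficients. Hence $Z_+\equiv0$ by the strong maximum principle.

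The function $\zeta=A/\overline{P(u)}$ then has modulus one, and
\[
D\zeta=\overline{P'(u)}\;\frac{q^2-|A|^2}{\overline{P(u)}^{\,2}}=0 .
\]
So $\zeta$ is antiholomorphic, and therefore constant. A rotation of $z$ makes it equal to $1$.

The second assertion follows from the identity, valid for all smooth maps $v$,
\begin{equation}\label{calib}
\tfrac12|\nabla v|^2+W(v)=\tfrac12\big|\bar Dv-\overline{P(v)}\big|^2+\det\nabla v+\Re\bar D\big(f(v)\big),
\end{equation}
in which the last two terms are null Lagrangians.
\end{proof}

A connection $U$ from $a$ to $b$ satisfies $|U'|=|P(U)|$ by conservation of energy. The lemma, applied to $U(x)$, then gives the formula of \cite{ABC}: for some $\zeta$ with $|\zeta|=1$,
\begin{equation}\label{conn}
U'=\zeta\,\overline{P(U)},\qquad (f(U))'=\zeta|P(U)|^2,\qquad |f(b)-f(a)|=\int_\R|P(U)|^2 .
\end{equation}
In particular $f$ maps the orbit injectively onto the open segment between $f(a)$ and $f(b)$.

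A one-dimensional solution that satisfies \eqref{linear} has finite action. It is therefore a connection, and it satisfies (i)--(iv). \emph{For the rest of this section $u$ satisfies \eqref{linear} and is not one-dimensional.}

Let $s_1\ge s_2\ge0$ be the singular values of $\nabla u$. Then \eqref{bound} reads $s_1+s_2\le q$. The matrices $\Lambda$ and $\nabla u^\top\nabla u$ have the same eigenvectors, and the eigenvalues $\lambda_i=\omega+s_i^2$ of $\Lambda$ satisfy
\begin{equation}\label{eig}
\begin{split}
\lambda_1-qs_1&=\tfrac12(q-s_1-s_2)(q-s_1+s_2)\ge0,\\
\lambda_2-qs_2&=\tfrac12(q-s_1-s_2)(q+s_1-s_2)\ge0 .
\end{split}
\end{equation}
Consequently
\begin{equation}\label{short}
q\,|\partial_eu|\le|\Lambda e|\qquad\text{for all }e\in\R^2 .
\end{equation}

\begin{lemma}\label{F}
The set $\Pi$ is compact, $\Lambda$ is positive definite, and $\nabla h$ is a diffeomorphism of $\R^2$ onto $\Int\Pi$. There is a continuous map $F:\Pi\to\C$ such that $u=F(\nabla h)$, and $f\circ F$ is $1$-Lipschitz.
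\end{lemma}

\begin{proof}
By \eqref{airy} and \eqref{linear}, the mean of $h$ over $\partial B_R$ is $O(R)$. After subtracting a tangent plane, $h$ is nonnegative and subharmonic. Hence $h=O(|z|)$, and by convexity $\nabla h$ is bounded.

Fix a unit vector $e$ and set $\psi=D\partial_eh=\overline{\Lambda e}$. By \eqref{short},
\[
|\bar D\psi|=|\partial_e(q^2)|\le2|P'(u)|\,q\,|\partial_eu|\le C|\psi| .
\]
By the similarity principle \cite[Chapter III]{Ve}, such a function either vanishes identically or has only isolated zeros, each of positive winding number. The first case gives $\partial_eu=0$, which we have excluded. Since $\Lambda e\cdot e\ge0$, the values of $\psi$ lie in a closed half-plane, and all winding numbers vanish. So $\psi$ has no zeros.

Thus $\Lambda$ is positive definite. The map $\nabla h$ is injective and open, and its image is $\Int\Pi$.

On $\Int\Pi$ define $F=u\circ(\nabla h)^{-1}$. By \eqref{short} we have $|P(F)|\,|\partial_eF|\le|e|$. So $f\circ F$ is $1$-Lipschitz, and $F$ is $1$-Lipschitz for the length metric $|P(u)||du|$. This metric is complete and induces the usual topology, so $F$ extends continuously to $\Pi$.
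\end{proof}

\begin{lemma}\label{ends}
$\Pi$ is a polygon. Let $p_1,\dots,p_k$ be its vertices in counterclockwise order, let $n_j$ be the outer normal to $[p_j,p_{j+1}]$, and let $b_j=F(p_j)$. Then $u$ has $k$ ends with these data, and
\begin{equation}\label{sides}
|f(b_{j+1})-f(b_j)|=|p_{j+1}-p_j| .
\end{equation}
Moreover there is $c\in\R^k$ such that
\begin{equation}\label{hdecay}
|h(z)-p_j\cdot z-c_j|+|\nabla h(z)-p_j|\le Ce^{-\alpha\dist(z,\Gamma)},\qquad z\in S_j .
\end{equation}
\end{lemma}

\begin{proof}
Let $p$ be an exposed point of $\Pi$, say $\Pi_e=\{p\}$. By \eqref{face}, $\nabla h(\cdot+te)\to p$ locally uniformly as $t\to+\infty$. Passing to the limit in $\Delta h=|P(F(\nabla h))|^2$, in the sense of distributions, we find that $F(p)$ is a well.

Suppose that there are infinitely many exposed points. By continuity of $F$, two of them, $p'\ne p''$, bound an arc of $\partial\Pi$ on which $|F-a|<r_0/2$ for some well $a$. Let $e',e''$ be exposing directions for $p',p''$. Let $I$ be the arc of directions from $e'$ to $e''$ whose faces lie in this boundary arc. By \eqref{face}, $|u(z)-a|<r_0$ when $|z|$ is large and $z/|z|$ lies in a small neighborhood of $I$. By \eqref{exp}, $|\Lambda|\le Ce^{-\alpha|z|}$ on the cone over $I$. Integration along circular arcs gives $\nabla h(Re')-\nabla h(Re'')\to0$, that is, $p'=p''$.

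So there are finitely many exposed points. A compact convex set is the closed convex hull of its exposed points \cite[Section 18]{Ro}. Hence $\Pi$ is a polygon, and $S_j$ is its normal cone at $p_j$.

Let $e_j$ be the unit bisector of $S_j$. By \eqref{face} and \eqref{exp}, $\Lambda$ decays exponentially in a cone around $e_j$, and hence so does $\nabla h-p_j$. The function
\[
t\mapsto h(z+te_j)-p_j\cdot(z+te_j)
\]
is nonincreasing, because $\nabla h\in\Pi$. By the decay it has a finite limit $c_j$, independent of $z$. Therefore
\begin{equation}\label{between}
\max_j\,(p_j\cdot z+c_j)\le h(z)\le h(0)+\max_j\,p_j\cdot z .
\end{equation}
Thus the convex function $h-p_j\cdot z$ is bounded on $S_j$, and $|\nabla h-p_j|\le C/\dist(z,\Gamma)$ there. Since $u=F(\nabla h)$, \eqref{exp} now gives \eqref{decay}. The same bound follows for $\Lambda$, and two integrations in the direction $e_j$ give \eqref{hdecay}.

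The functions $h(\cdot+tn_j)-t\,p_j\cdot n_j$ are nonincreasing in $t$ and, by \eqref{between}, locally bounded below. As $t\to+\infty$ they converge, locally with all derivatives, to a function $h_j$. By \eqref{face}, $\nabla h_j$ takes values in $[p_j,p_{j+1}]$. Hence $\partial_{n_j}h_j$ is constant, and $\nabla h_j$ depends only on $s=z\cdot in_j$. By \eqref{hdecay}, it tends to $p_j$ as $s\to-\infty$ and to $p_{j+1}$ as $s\to+\infty$.

It follows that $u(\cdot+tn_j)$ converges to the solution $F(\nabla h_j)=U_j(s)$, which has limits $b_j$ and $b_{j+1}$. Moreover
\[
\int_\R|P(U_j)|^2ds=\int_\R\Delta h_j\,ds=|p_{j+1}-p_j|>0 .
\]
So $U_j$ is a connection, and \eqref{sides} follows from \eqref{conn}.
\end{proof}

We now construct test fields for $Q$. Regard $\Lambda$ as a function of $p=\nabla h(z)\in\Int\Pi$. For $\gamma\in\R^k$, Proposition \ref{saddle} gives a solution $\eta$ of
\begin{equation}\label{eta}
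\tr(\Lambda^2\nabla^2\eta)=0\quad\text{in }\Int\Pi
\end{equation}
that is affine on each side of $\Pi$ and satisfies $\eta(p_j)=\gamma_j$. It depends linearly on $\gamma$ and has bounded gradient. On $\R^2$ define
\[
X=\nabla\eta(\nabla h),\qquad v_\gamma=\nabla u\,X,\qquad Y=\Lambda\,\nabla^2\eta(\nabla h)\,\Lambda,\qquad\kappa=\omega^2-(\det\nabla u)^2 .
\]
By \eqref{bound} we have $\kappa\ge0$, and $\kappa=0$ exactly where equality holds in \eqref{bound}. By \eqref{eta} the symmetric matrix $Y$ is trace free. So $Y^2=\|Y\|^2I$, where $\|Y\|$ is the operator norm, and $\cof Y=-Y$.

\begin{lemma}\label{second}
For every $\chi\in C_c^\infty(\R^2)$,
\begin{equation}\label{key}
Q(\chi v_\gamma)\le-\frac12\int\chi^2\,\frac{\kappa\,q^2\|Y\|^2}{(\det\Lambda)^2}+\frac32\int q^2|X|^2|\nabla\chi|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\xi$ be a smooth vector field with compact support, and let $u_t=u\circ(\mathrm{id}+t\xi)^{-1}$. After a change of variables the energy density of $u_t$ is
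\[
\Big(\tfrac12\big|\nabla u\,(I+t\nabla\xi)^{-1}\big|^2+W(u)\Big)\det(I+t\nabla\xi).
\]
Its second derivative at $t=0$ is $\mathcal B(\nabla\xi,\nabla\xi)$, where $\mathcal B$ is the symmetric bilinear form on $2\times2$ matrices given by
\[
\mathcal B(M,M)=|\nabla u\,M|^2+2\omega\det M,
\]
that is,
\[
\mathcal B(M,M')=\big\langle\nabla u^\top\nabla u\,M+\omega\cof M,\,M'\big\rangle .
\]
Since $u$ is a critical point, $Q(\nabla u\,\xi)=\int\mathcal B(\nabla\xi,\nabla\xi)$.

Take $\xi=\chi X$. Then $\nabla\xi=\chi M+M'$, with $M=\nabla X=\Lambda^{-1}Y$ and $M'=X\otimes\nabla\chi$. We have $\cof M=-\Lambda Y/\det\Lambda$ and
\[
s_1^2\lambda_2-\omega\lambda_1=s_2^2\lambda_1-\omega\lambda_2=s_1^2s_2^2-\omega^2=-\kappa .
\]
Computing in a basis of eigenvectors of $\Lambda$, we find
\[
\nabla u^\top\nabla u\,M+\omega\cof M=-\frac{\kappa}{\det\Lambda}\,Y .
\]
Since $\langle Y,M\rangle=\|Y\|^2\tr\Lambda^{-1}$ and $\tr\Lambda^{-1}=q^2/\det\Lambda$, it follows that
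\[
\mathcal B(M,M)=-\frac{\kappa\,q^2\|Y\|^2}{(\det\Lambda)^2}
\]
and
\[
2|\chi\,\mathcal B(M,M')|\le\frac{2\kappa\|Y\|}{\det\Lambda}|\chi||X||\nabla\chi|
\le\frac{\chi^2\kappa\,q^2\|Y\|^2}{2(\det\Lambda)^2}+\frac{2\kappa}{q^2}|X|^2|\nabla\chi|^2 .
\]
Finally $\kappa\le\omega^2\le q^4/4$, and $\mathcal B(M',M')=|\nabla u\,X|^2|\nabla\chi|^2\le q^2|X|^2|\nabla\chi|^2$. Adding these estimates gives \eqref{key}.
\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{thm2}}

Lemma \ref{ends} gives the description of the ends. Lemma \ref{rigid} gives (iii)$\Rightarrow$(iv)$\Rightarrow$(i), and (i)$\Rightarrow$(ii) is clear.

Let $k=3$. By \eqref{sides} we can compose $f\circ F$ with an isometry of $\C$ to obtain a $1$-Lipschitz map $\phi$ that fixes the three vertices of $\Pi$. If $p=\sum\theta_jp_j$ is a convex combination, then
\[
|\phi(p)-p|^2+\sum\theta_j|p-p_j|^2=\sum\theta_j|\phi(p)-p_j|^2\le\sum\theta_j|p-p_j|^2 .
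\]
Hence $\phi$ is the identity. So equality holds in \eqref{short}, and $\lambda_2=qs_2$. By \eqref{eig} we get $s_1+s_2=q$, which is (iii).

Assume now that (iii) fails. Then $k\ge4$ and $\kappa>0$ everywhere. The vectors $\gamma$ that are the vertex values of an affine function form a subspace of $\R^k$ of dimension three. Let $E$ be a complement. For $\gamma\in E\setminus\{0\}$ the function $\eta$ is not affine, so $Y\not\equiv0$.

Let $\chi_R$ be a cut-off function equal to $1$ on $B_R$, supported in $B_{2R}$, with $|\nabla\chi_R|\le2/R$. Since $E$ has finite dimension, there is $\delta>0$ such that the first integral in \eqref{key}, with $\chi=\chi_R$, is at least $\delta|\gamma|^2$ for all $\gamma\in E$ and all large $R$. By \eqref{linear} the second integral is at most $C|\gamma|^2/R$. So for large $R$ the form $\gamma\mapsto Q(\chi_Rv_\gamma)$ is negative definite on $E$, and the Morse index is at least $k-3\ge1$. In particular (ii) fails. This proves Theorem \ref{thm2}.

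\begin{remark}
If $P(u)=u^2-1$ and $u$ is real, the fields $v_\gamma$ are real. So a solution of the scalar Allen--Cahn equation with $2l\ge4$ ends has Morse index at least $2l-3$. Compare the lower bound $l-1$ in \cite{Ma}.
\end{remark}

\section{The proof of Theorem \ref{thm3}}\label{s4}

\subsection{Reduction to a scalar equation}

Two wells are joined by at most one orbit of connections. Indeed, by \eqref{conn}, two such orbits would solve the same first order equation, so they would be disjoint and would bound a Jordan domain. The nonconstant harmonic function $\Im(\bar\zeta f)$ would be constant on its boundary, which is impossible.

Fix a convex cycle. By \eqref{conn}, its wells and connections form a Jordan curve which $\bar f$ maps injectively onto $\partial\Pi$. Let $\Omega$ be the interior of this curve. By the argument principle, $\bar f$ is a homeomorphism of the closure of $\Omega$ onto $\Pi$, and $P\ne0$ in $\Omega$. Let $F$ be the inverse map, and set
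\[
G=|P\circ F|^2\qquad\text{on }\Pi .
\]
The function $G$ is Lipschitz, since $|\nabla G|\le2|P'(F)|$ in $\Int\Pi$. It vanishes only at the vertices. Near a well $b_j$, both $|P(u)|^2$ and $|f(u)-f(b_j)|$ are comparable to $|u-b_j|^2$. Hence
\begin{equation}\label{Glow}
G(p)\ge\alpha\min_j|p-p_j|,\qquad p\in\Pi .
\end{equation}
We extend $G$ to a bounded Lipschitz function on $\R^2$.

A complex function $\psi$ has the form $Dw$, with $w$ real, exactly when $\bar D\psi$ is real. In that case $\Delta w=\bar D\psi$. For a map $u$ that avoids the wells, \eqref{first} is equivalent to $\bar D(f(u))=|P(u)|^2$. So the solutions of \eqref{first} with values in $\Omega$ are the maps $u=F(\nabla h)$, where
\begin{equation}\label{scalar}
\Delta h=G(\nabla h),\qquad\nabla h\in\Int\Pi .
\end{equation}
For any solution of \eqref{first}, the function $h$ defined by $Dh=f(u)$ also satisfies \eqref{airy}. Indeed $\Delta h=2W(u)$, and
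\[
h_{xx}-h_{yy}-2ih_{xy}=P(u)\,Du=D\bar u\,Du=|u_x|^2-|u_y|^2-2i\,u_x\cdot u_y .
\]

\begin{lemma}\label{max}
Let $w\in C^2(\R^2)$ be bounded, with $|\Delta w|\le C|\nabla w|$. If $w(z)\to0$ as $\dist(z,\Gamma)\to+\infty$, then $w=0$.
\end{lemma}

\begin{proof}
Suppose that $m=\sup w>0$, and let $w(z_l)\to m$. The function $m-w\ge0$ solves a linear equation with bounded drift. By Harnack's inequality, $\sup_{B_R(z_l)}(m-w)\to0$ for each $R$. But every disc of radius $R$ contains a point at distance at least $\alpha R$ from $\Gamma$. For large $R$ this is a contradiction. The same argument applies to $-w$.
\end{proof}

\begin{lemma}\label{exist}
For each $c\in\R^k$, problem \eqref{scalar}, \eqref{asym} has exactly one solution.
\end{lemma}

\begin{proof}
The difference of two solutions is Lipschitz and tends to zero away from $\Gamma$, so it is bounded. It vanishes by Lemma \ref{max}.

For existence, let $\ell_j(z)=p_j\cdot z+c_j$ and, for $\mu>0$, set
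\[
h_-=\max_j\ell_j,\qquad h_+=\frac1\mu\log\sum_je^{\mu\ell_j}.
\]
Then $0\le h_+-h_-\le\mu^{-1}\log k$, and $h_+-h_-\to0$ as $\dist(z,\Gamma)\to+\infty$. The weights $\theta_j=e^{\mu(\ell_j-h_+)}$ add up to one, and $\nabla h_+=\sum\theta_jp_j\in\Pi$. For every $l$,
\[
\Delta h_+=\mu\sum_j\theta_j|p_j-\nabla h_+|^2\le\mu\sum_j\theta_j|p_j-p_l|^2\le C\mu(1-\theta_l).
\]
Since $p_l$ is a vertex, $1-\theta_l\le C|\nabla h_+-p_l|$. In view of \eqref{Glow}, we can fix $\mu$ so small that $\Delta h_+\le G(\nabla h_+)$.

For $\varepsilon\in(0,1)$ consider the equation
\[
\Delta h=G(\nabla h)+\varepsilon(h-h_-).
\]
Each $\ell_j$ is a subsolution, and $h_+$ is a supersolution. Since $G$ is bounded and Lipschitz, Schauder's fixed point theorem gives a solution in $B_R$ with boundary values $h_+$. By comparison it lies between $h_-$ and $h_+$. Letting $R\to+\infty$ we obtain an entire solution $h^\varepsilon$ with $h_-\le h^\varepsilon\le h_+$.

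Fix $\xi\in\R^2$ and let $H(\xi)=\max_jp_j\cdot\xi$. We have $h_-(\cdot+\xi)-h_-\le H(\xi)$. So the bounded function $w=h^\varepsilon(\cdot+\xi)-h^\varepsilon-H(\xi)$ satisfies
\[
\Delta w\ge-C|\nabla w|+\varepsilon w .
\]
Evaluating at a maximum point of $w-t\sqrt{1+|z|^2}$ and letting $t\to0^+$, we find $w\le0$. As $\xi$ is arbitrary, $\nabla h^\varepsilon\in\Pi$.

By interior estimates, $h^\varepsilon$ converges in $C^2_{\rm loc}$, along a sequence $\varepsilon\to0$, to a solution $h$ of $\Delta h=G(\nabla h)$ with $h_-\le h\le h_+$ and $\nabla h\in\Pi$. It satisfies \eqref{asym}.

Let $n$ be the outer normal to a side of $\Pi$. Then $\partial_nh\in W^{2,r}_{\rm loc}$ for all finite $r$, and $|\Delta\partial_nh|\le C|\nabla\partial_nh|$. If $\nabla h$ touched this side, $\partial_nh$ would be constant by the strong maximum principle \cite[Theorem 9.6]{GT}. This is incompatible with the boundedness of $h-h_-$. Hence $\nabla h\in\Int\Pi$, and $h$ is smooth.
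\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{thm3}}

Lemma \ref{exist} gives the existence and uniqueness of $u_c=F(\nabla h)$. Property (ii) follows from uniqueness, since $u_c$ determines $h$ up to a constant. By Lemma \ref{rigid}, $u_c$ is a minimizer. Since $h-h_-$ is bounded, the closure of the range of $\nabla h$ is $\Pi$, so $u_c$ is not one-dimensional. Lemmas \ref{F} and \ref{ends} now give (i).

Conversely, a constant minimizer is a well by \eqref{linear}. Let $u$ be a minimizer that is not constant or one-dimensional. By Theorem \ref{thm2} we can assume that it solves \eqref{first}, and we can choose $h$ in \eqref{airy} with $\nabla h=\overline{f(u)}$. Then in Lemma \ref{ends} we have $p_j=\overline{f(b_j)}$, so $(b_1,\dots,b_k)$ is a convex cycle. The map $F$ of Lemma \ref{F} is a continuous right inverse of $\bar f$ on $\Pi$, and it sends $\partial\Pi$ onto $\partial\Omega$. Hence $u$ takes values in $\Omega$. By \eqref{hdecay}, $u=u_c$.

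It remains to prove (iii). Let $u=u_c$ and $\mathcal Dv=\bar Dv-\overline{P'(u)v}$. By \eqref{calib},
\begin{equation}\label{square}
Q(v)=\int|\mathcal Dv|^2,\qquad v\in C_c^\infty(\R^2;\R^2).
\end{equation}
In particular $-\Delta+W_{uu}(u)=\mathcal D^*\mathcal D$.

Here $\kappa\equiv0$, so \eqref{key} and \eqref{square} give $\int_{B_R}|\mathcal Dv_\gamma|^2\le C/R$. Thus each $v_\gamma$ is a bounded solution of the linearized equation. Since $qs_2=\lambda_2>0$, the matrix $\nabla u$ is invertible, and $v_\gamma=0$ only if $\eta$ is constant. So the dimension in (iii) is at least $k-1$.

Now let $v$ be any bounded solution of the linearized equation. Far from $\Gamma$ we have $\Delta|v|^2\ge\alpha|v|^2$, and therefore $|v|\le Ce^{-\alpha\dist(z,\Gamma)}$. It follows that
\[
\int_{B_R}|\mathcal Dv|^2\le Q(\chi_Rv)=\int|\nabla\chi_R|^2|v|^2\le\frac CR ,
\]
and so $\mathcal Dv=0$. Together with \eqref{first} this gives
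\[
\bar D\big(P(u)v\big)=2\Re\big(\overline{P(u)}P'(u)v\big).
\]
Hence $P(u)v=Dw$ for a real function $w$ with $|\Delta w|\le C|\nabla w|$. Integrating along the bisector of $S_j$, we find constants $w_j$ such that $|w-w_j|\le Ce^{-\alpha\dist(z,\Gamma)}$ in $S_j$. If all the $w_j$ are equal, then $w$ is constant by Lemma \ref{max}, and $v=0$. So $v\mapsto(w_j)$ is an injective linear map into $\R^k/\R(1,\dots,1)$, and the dimension is at most $k-1$. This proves Theorem \ref{thm3}.

\begin{proof}[Proof of Corollary \ref{cor}]
(i) A convex cycle must use all three wells and all three connections. Suppose that the three connections exist. If the values $f(a_j)$ were collinear, these connections would form a Jordan curve on which $\Im(\bar\zeta f)$ is constant for some $\zeta\neq0$, which is impossible. So there is exactly one convex cycle, up to cyclic relabeling.

Every $c\in\R^3$ has the form $c_j=p_j\cdot\xi+t$. Hence the maps $u_c$ are translates of each other. The assertions now follow from Theorems \ref{thm2} and \ref{thm3}.

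(ii) Take $f(u)=u^{N+1}/(N+1)-u$. Since $\Re f'<0$ in the open unit disc, $f$ is injective on the closed disc. On the unit circle $|f|\ge r:=N/(N+1)$, so the image of the closed disc contains $\{|w|\le r\}$. The values $f(a_j)=-ra_j$ are the vertices of a regular polygon. Each chord between two of them lifts to an arc that joins the corresponding wells and meets no other well. This arc is an orbit of $U'=\zeta\overline{P(U)}$, and hence a connection. So any $k\ge3$ wells form a convex cycle.

For the cycle of all $N$ wells, $G$ is invariant under the dihedral group. By uniqueness, so is the solution $h$ with $c=0$. Since $f$ commutes with this group, so does the map $z\mapsto u_0(\bar z)$. For $N=3$, the last assertion follows from (i).
\end{proof}

\appendix
\section{Appendix}

We prove the fact used for \eqref{eta}. The gradient bound is a version of Rad\'o's lemma on saddle surfaces; see \cite[Chapter 12]{GT}.

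\begin{proposition}\label{saddle}
Let $\Pi$ be a convex polygon with vertices $p_1,\dots,p_k$. Let $\mathsf a$ be a smooth field of positive definite symmetric matrices on $\Int\Pi$. For each $\gamma\in\R^k$ there is a unique $\eta\in C(\Pi)\cap C^\infty(\Int\Pi)$ that is affine on each side and satisfies
\[
\tr(\mathsf a\nabla^2\eta)=0,\qquad\eta(p_j)=\gamma_j .
\]
It depends linearly on $\gamma$, and $|\nabla\eta|\le C|\gamma|$.
\end{proposition}

\begin{proof}
Uniqueness and linearity follow from the maximum principle.

Let $\eta_-(p)$ and $\eta_+(p)$ be the minimum and the maximum of $\sum\theta_j\gamma_j$ over all convex combinations $p=\sum\theta_jp_j$. Then $\eta_-$ is a maximum, and $\eta_+$ a minimum, of finitely many affine functions. Both take the prescribed values on $\partial\Pi$. Solve the Dirichlet problem with data $\eta_-$ on a sequence of smooth domains that exhausts $\Int\Pi$. The solutions lie between $\eta_-$ and $\eta_+$. By interior estimates a subsequence converges to the required function $\eta$.

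Let $p$ be an interior point with $\nabla^2\eta(p)\ne0$, and let $\ell$ be the affine function tangent to $\eta$ at $p$. By the equation, $p$ is a nondegenerate saddle of $\eta-\ell$. So near $p$ there are four sectors on which $\eta-\ell$ has alternating signs.

These sectors lie in four different components of $\{\eta\ne\ell\}\cap\Int\Pi$. Otherwise a closed curve through $p$ would enclose a component of the opposite sign, against the maximum principle. Again by the maximum principle, each of the four components reaches a point of $\partial\Pi$ where $\eta-\ell$ has the same strict sign. We thus obtain four boundary points, in cyclic order, with alternating signs. Since $\eta-\ell$ is affine on each side, each point can be moved to a vertex without changing sign.

So there are vertices $v_1,v_2,v_3,v_4$, in cyclic order, with
\[
\ell(v_1),\ \ell(v_3)\le|\gamma|,\qquad\ell(v_2),\ \ell(v_4)\ge-|\gamma| .
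\]
At the crossing point of the diagonals $[v_1,v_3]$ and $[v_2,v_4]$ we get $|\ell|\le|\gamma|$. It follows that $|\ell(v_i)|\le C|\gamma|$ for all $i$, and so $|\nabla\eta(p)|=|\nabla\ell|\le C|\gamma|$, with $C$ depending only on $\Pi$.

On the open set $\{|\nabla\eta|>C|\gamma|\}$ we therefore have $\nabla^2\eta=0$. So $\nabla\eta$ is constant on each of its components, and each component is closed in $\Int\Pi$. Hence either this set is empty, or $\eta$ is affine. In the latter case the bound is clear.
\end{proof}

\end{document}
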